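\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}{Remark}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Gram determinants, partial density functions and the K-energy}
\author{Claude}
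\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle over a projective manifold $X$. A metric on $L$ defines a Gram determinant on $H^0(X,L^k)$, whose leading asymptotics as $k\to\infty$ are given by the Monge--Amp\`ere energy of the plurisubharmonic envelope. We find the second term for every continuous metric and every metric of finite energy, in all dimensions. It is expressed by the K-energy and the entropy of the envelope, and it is finite exactly when the entropy is finite. As an application we identify the coefficient of $k^{n-1}$ in the partial density function of any submanifold, integrated along a path of metrics, for all vanishing orders below the Seshadri constant. No symmetry and no regularity of the forbidden region are assumed. We also prove that Chow norms $\Gamma$-converge to the K-energy, and we obtain a converse to Donaldson's theorem on balanced metrics: if they stay bounded in energy, then $c_1(L)$ contains a K\"ahler metric of constant scalar curvature.
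\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Polarized manifolds and Gram determinants}

Let $X$ be a connected projective manifold of dimension $n$, and let $(L,h)$ be a Hermitian line bundle whose Chern form $\omega\in c_1(L)$ is K\"ahler. Write
\[
R_k=H^0(X,L^k),\qquad N_k=\dim R_k,\qquad V=\int_X\omega^n,\qquad dd^c=\frac{i}{2\pi}\partial\bar\partial .
\]
For a potential $u$, put $\omega_u=\omega+dd^cu$ and $\MA(u)=\omega_u^n/V$. We denote by $\cH$ the space of smooth $u$ with $\omega_u>0$, and by $\cE^1$ the space of $\omega$-plurisubharmonic ($\omega$-psh) functions of finite energy.

The second coefficient in the expansion of the density function of $R_k$ is half the scalar curvature. This fact links projective embeddings to K\"ahler metrics of constant scalar curvature (cscK metrics). Pokorny and Singer \cite{PS} computed the corresponding coefficient for sections vanishing to high order along a submanifold, when all the data are toric, and asked what happens in general. The difficulty is that such sections avoid a region whose boundary need not be smooth. The same difficulty arises for any metric on $L$ that fails to be smooth and positively curved. We shall show that it disappears if one works with the Gram determinant, of which the density function is the logarithmic derivative.

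\begin{dfn}
A \emph{weight} is either a continuous function $\phi:X\to(-\infty,+\infty]$ which is not identically $+\infty$, or an element of $\cE^1$. Its \emph{envelope} $P(\phi)$ is the largest $\omega$-psh function below $\phi$. A measure $\nu$ is \emph{admissible} for $\phi$ if $\nu=e^g\MA(0)$, with $g:X\to[-\infty,\infty)$ upper semicontinuous, and $\nu(\{\phi<\infty\})>0$.
\end{dfn}

These data define an inner product $\Hilb_k(\phi,\nu)$ on $R_k$, with
\[
\|s\|^2=\int_X|s|^2_{h^k}\,e^{-k\phi}\,\rd\nu .
\]
If $H$ is any inner product on $R_k$, then $\det H$ means its determinant in a basis that is orthonormal for $\Hilb_k(0,\MA(0))$. For large $k$ and an $H$-orthonormal basis $(s_i)$, put
\[
\FS_k(H)=\frac1k\log\Big(\frac1{N_k}\sum_i|s_i|^2_{h^k}\Big)\in\cH .
\]
When $H=\Hilb_k(\phi,\nu)$, the density function defines the probability measure
\begin{equation}\label{beta}
\beta_k(\phi,\nu)=\frac1{N_k}\sum_i|s_i|^2_{h^k}\,e^{-k\phi}\,\nu=e^{k(\FS_k(H)-\phi)}\nu .
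\end{equation}

Next we recall the functionals that appear in the answer. For $u,v\in\cE^1$ and a smooth closed real $(1,1)$-form $\chi$, let
\begin{gather*}
E(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega^{n-j},\qquad
E_\chi(u)=\frac1V\sum_{j=0}^{n-1}\int_Xu\,\chi\wedge\omega_u^j\wedge\omega^{n-1-j},\\
J_\chi=E_\chi-\bar\chi E,\qquad \bar\chi=\frac nV\int_X\chi\wedge\omega^{n-1},\qquad
I(u,v)=\int_X(u-v)\big(\MA(v)-\MA(u)\big).
\end{gather*}
We abbreviate $I(u,0)$ to $I(u)$. The entropy is
\[
\Ent_\nu(u)=\int_X\log\frac{\MA(u)}{\nu}\,\MA(u),
\]
taken to be $+\infty$ unless $\MA(u)\ll\nu$. For a smooth volume form $\nu$, let $\Ric\nu=-dd^c\log\nu\in c_1(X)$. The \emph{K-energy} is
\begin{equation}\label{M}
M(u)=\Ent_\nu(u)-\Ent_\nu(0)-J_{\Ric\nu}(u),
\end{equation}
and it does not depend on the choice of the smooth volume form $\nu$.

Berman and Boucksom \cite{BB} proved that $N_k^{-1}\log\det\Hilb_k(\phi,\nu)=-kE(P(\phi))+o(k)$ when $\phi$ is continuous and $\nu$ is a volume form. Our main theorem gives the next term.

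\begin{thm}\label{main}
Let $\phi$ be a weight, let $\nu$ be admissible for $\phi$, and put $u=P(\phi)$ and $H_k=\Hilb_k(\phi,\nu)$.
\begin{enumerate}
\item[(i)] If $\Ent_\nu(u)<\infty$, then
\begin{equation}\label{expansion}
\frac1{N_k}\log\det H_k=-kE(u)+\frac12M(u)-\Ent_\nu(u)+o(1).
\end{equation}
If $\Ent_\nu(u)=\infty$, then $N_k^{-1}\log\det H_k+kE(u)\to-\infty$.
\item[(ii)] If $\Ent_\nu(u)<\infty$, then $\beta_k(\phi,\nu)\to\MA(u)$ in total variation, and $I(\FS_k(H_k),u)=o(k^{-1})$.
\item[(iii)] If in addition $\phi$ is continuous, then for every $f\in C^\infty(X)$,
\[
\int_Xf\,\beta_k(\phi,\nu)=\int_Xf\,\MA(u)+o(k^{-1/2}).
\]
\end{enumerate}
\end{thm}

\begin{rmk}
If $\phi$ is smooth and $\nu$ is a volume form, then $\MA(u)$ has bounded density \cite{Ber}. So \eqref{expansion} holds whatever the curvature of $he^{-\phi}$, and however singular the boundary of the contact set $\{u=\phi\}$. The dichotomy in (i) resembles Szeg\H{o}'s theorem on Toeplitz determinants, with finite entropy in place of the Szeg\H{o} condition.
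\end{rmk}

\subsection{Application to partial density functions}

Let $Y\subset X$ be a complex submanifold of positive codimension, and let $\pi:\hat X\to X$ be the blow-up along $Y$, with exceptional divisor $\Sigma$. Fix a rational number $t$ with $0<t<\ve(Y)$, where $\ve(Y)$ is the Seshadri constant. Thus $\hat L=\pi^*L-t\Sigma$ is an ample $\mathbb Q$-line bundle. This is the range of $t$ used in the theory of slope stability \cite{RT}. For $tk\in\mathbb N$, let
\[
\hat R_{tk}=H^0(X,L^k\otimes\cI_Y^{tk})=H^0(\hat X,\hat L^k),\qquad
\dim\hat R_{tk}=A_0(t)k^n+A_1(t)k^{n-1}+O(k^{n-2}).
\]
Given $\phi\in\cH$, choose a basis $(s_i)$ of $\hat R_{tk}$ that is orthonormal for $\Hilb_k(\phi,\omega_\phi^n/n!)$. The \emph{partial density function} is $\hat\rho_{tk}(\phi)=\sum|s_i|^2_{h^k}e^{-k\phi}$, and we write
\[
\langle\hat\rho_{tk}(\phi),f\rangle=\int_Xf\,\hat\rho_{tk}(\phi)\,\frac{\omega_\phi^n}{n!}.
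\]

Let $\sigma$ be the canonical section of $\mathcal O(\Sigma)$. Choose a metric on $\mathcal O(\Sigma)$ for which the induced metric on $\hat L$ has a K\"ahler Chern form $\hat\omega$. Let $\hat E$ and $\hat M$ be the energy and the K-energy of $(\hat X,\hat\omega)$. On $\hat X$, define
\[
\hat\phi=\pi^*\phi-t\log|\sigma|^2,\qquad u_\phi=P(\hat\phi),\qquad D(\phi)=\{u_\phi=\hat\phi\},
\]
where the envelope is taken with respect to $\hat\omega$. Then $D(\phi)$ is a compact subset of $\hat X\setminus\Sigma=X\setminus Y$. Its complement in $X$ is the forbidden region.

\begin{thm}\label{partial}
Let $k\to\infty$ with $tk\in\mathbb N$. For $\phi\in\cH$ and $f\in C^\infty(X)$,
\begin{equation}\label{half}
\langle\hat\rho_{tk}(\phi),f\rangle=k^n\int_{D(\phi)}f\,\frac{\omega_\phi^n}{n!}+o(k^{n-1/2}).
\end{equation}
For any smooth path $(\phi_\tau)_{0\leq\tau\leq1}$ in $\cH$,
\begin{equation}\label{path}
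\int_0^1\langle\hat\rho_{tk}(\phi_\tau),\dot\phi_\tau\rangle\,\rd\tau
=k^n\int_0^1\!\!\int_{D(\phi_\tau)}\dot\phi_\tau\,\frac{\omega_{\phi_\tau}^n}{n!}\,\rd\tau+Bk^{n-1}+o(k^{n-1}),
\end{equation}
where
\[
B=\Big[A_1(t)\hat E(u_{\phi_\tau})-\frac{A_0(t)}2\hat M(u_{\phi_\tau})\Big]_{\tau=0}^{\tau=1}
+\int_0^1\!\!\int_{D(\phi_\tau)}dd^c\dot\phi_\tau\wedge\frac{\omega_{\phi_\tau}^{n-1}}{(n-1)!}\,\rd\tau .
\]
\end{thm}

\begin{proof}
Theorem~\ref{main} applies to $\hat L$, because the quantities $kE$, $M$ and $\Ent$ are unchanged when a line bundle is replaced by a power and the potentials are rescaled accordingly. Put $\hat V=\int\hat\omega^n=n!\,A_0(t)$ and $\nu_\phi=\pi^*\omega_\phi^n/\hat V$. Then $\hat\phi$ is a continuous weight and $\nu_\phi$ is admissible for it. Division by $\sigma^{tk}$ identifies our inner product on $\hat R_{tk}$ with a constant multiple of $\Hilb_k(\hat\phi,\nu_\phi)$. Hence
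\[
\hat\rho_{tk}(\phi)\,\omega_\phi^n/n!=(\dim\hat R_{tk})\,\beta_k(\hat\phi,\nu_\phi).
\]

Away from $\Sigma$ we have $\hat\omega+dd^c\hat\phi=\pi^*\omega_\phi$. By \S\ref{s_env}, the Monge--Amp\`ere measure of $u_\phi$ is therefore $1_{D(\phi)}\nu_\phi$, and so $\Ent_{\nu_\phi}(u_\phi)=0$. Now \eqref{half} follows from Theorem~\ref{main}(iii).

For the second statement, write $\beta_{k,\tau}=\beta_k(\hat\phi_\tau,\nu_{\phi_\tau})$ and $\Delta_\tau=\tr_{\omega_{\phi_\tau}}dd^c$. Integrate the variation formula \eqref{variation} along the path, and apply \eqref{expansion} at its two ends. The result is
\[
\int_0^1\!\!\int_X\Big(\dot\phi_\tau-\frac1k\Delta_\tau\dot\phi_\tau\Big)\beta_{k,\tau}\,\rd\tau
=\Big[\hat E(u_{\phi_\tau})-\frac1{2k}\hat M(u_{\phi_\tau})\Big]_{\tau=0}^{\tau=1}+o(k^{-1}).
\]
For each $\tau$, the probability measures $\beta_{k,\tau}$ converge to $1_{D(\phi_\tau)}\nu_{\phi_\tau}$. By dominated convergence, we may substitute this limit in the term containing $\Delta_\tau\dot\phi_\tau$, at the cost of $o(k^{-1})$. Letting $k\to\infty$ in the same way identifies the increment of $\hat E$ with the leading coefficient in \eqref{path}, divided by $A_0(t)$. It remains to multiply by $\dim\hat R_{tk}$.
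\end{proof}

When there is no vanishing condition, the coefficient of $k^{n-1}$ is half the scalar curvature, which is essentially the first variation of the K-energy. Theorem~\ref{partial} says that in general this role passes to the K-energy of the envelope. For toric data, \eqref{path} is an integrated form of the expansion in \cite[Theorem~1.1]{PS}.

\begin{rmk}
We do not prove a two-term expansion of $\hat\rho_{tk}(\phi)$ for a single metric, nor do we treat $t\geq\ve(Y)$. In the setting of Theorem~\ref{main}, such an expansion of $\beta_k$ is false in general. Already for $n=1$, a disconnected contact set can produce a second term that oscillates with $k$; see \cite{ACC}.
\end{rmk}

\subsection{Balanced metrics and constant scalar curvature}

For an inner product $H$ on $R_k$, define
\[
E_k(H)=-\frac1{kN_k}\log\det H,\qquad Z_k(H)=k\big(E(\FS_k(H))-E_k(H)\big).
\]
Up to normalization, $Z_k$ is the logarithm of the norm of the Chow point of $X$, embedded by an $H$-orthonormal basis \cite{Zh,D2}. Its critical points are called \emph{balanced}, and they are minima. The proof of Theorem~\ref{main} also shows that $2Z_k$ $\Gamma$-converges to the K-energy, in the following sense.

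\begin{thm}\label{gamma}
Let $u\in\cE^1$. If $H_k$ are inner products on $R_k$ with $I(\FS_k(H_k),u)\to0$, then
\[
\liminf_{k\to\infty}2Z_k(H_k)\geq M(u).
\]
If $M(u)<\infty$, then $H_k=\Hilb_k(u,\MA(0))$ is such a sequence, and $2Z_k(H_k)\to M(u)$.
\end{thm}

Donaldson \cite{D1} proved that if $c_1(L)$ contains a cscK metric and $\Aut(X,L)$ is discrete, then balanced metrics exist for large $k$ and converge to it. In the other direction he showed that a $C^\infty$ limit of balanced metrics is cscK. We replace smooth convergence by a bound on the energy.

\begin{thm}\label{converse}
The following are equivalent.
\begin{enumerate}
\item[(i)] The class $c_1(L)$ contains a cscK metric.
\item[(ii)] For infinitely many $k$ there are inner products $H_k$ on $R_k$ such that $I(\FS_k(H_k))$ is bounded and $\limsup 2Z_k(H_k)\leq\inf_\cH M$.
\end{enumerate}
In particular, suppose that balanced inner products $H_k$ exist for infinitely many $k$, and that $I(\FS_k(H_k))$ is bounded. Then $c_1(L)$ contains a cscK metric.
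\end{thm}

No assumption on automorphisms is made here. Since $I(v)\leq\sup v-\inf v$, a uniform bound on the balanced potentials is enough. When $\Aut(X,L)$ is discrete, the two theorems together give a dichotomy: balanced metrics either converge smoothly to a cscK metric, or leave every set on which $I$ is bounded.

\subsection{Relation to previous work}

The leading term of \eqref{expansion} is due to Berman and Boucksom \cite{BB}; for weights of finite energy see \cite{BF,DLR}. Weak convergence of $\beta_k$ for continuous weights is proved in \cite{BBWN}, and convergence in total variation for smooth weights in \cite{Ber}. For $\phi\in\cH$ the second term follows from the expansion of the density function \cite{D2,Bn2}, or from the asymptotics of analytic torsion \cite{BV}. When $n=1$, the Gram determinant is the partition function of a Coulomb gas. Its second term is then known, under regularity hypotheses on the potential or the equilibrium measure, from \cite{LS,BBNY,AS}. Those proofs use the decomposition of the energy into pair interactions, which is not available for $n\geq2$. To our knowledge, the second term was not known for general smooth weights when $n\geq2$, nor for arbitrary continuous or finite-energy weights in any dimension.

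Since \cite{PS}, precise asymptotics of partial density functions have been obtained in the presence of a circle or torus symmetry \cite{RS,ZZ,Sun}. For the closely related edge asymptotics of polynomial kernels, see \cite{HW} in dimension one and \cite{Mo} for special potentials in higher dimensions. The boundary of the forbidden region is smooth for small $t$ \cite{RWN}. Leading-order results hold in great generality; see \cite[Chapter~14]{Xia}.

Our proof rests on Berndtsson's convexity theorem \cite{Bn1,Bn2}, the convexity of the Chow norm \cite{Zh}, and the existence theorem of Chen and Cheng \cite{CC}. The idea of bounding a convex quantized functional from below at an almost critical point comes from \cite{D2,D3} and \cite{Li}. The quantization of $J_\chi$ that we use was studied in \cite{DK}, and the identity in \S\ref{s_identity} refines an application of Jensen's inequality in \cite{D2}. The new point is that twisted cscK metrics make these lower bounds sharp at every potential of finite energy. The two convex functionals then have a sum bounded by the entropy, which forces both to converge.

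Darvas and Zhang \cite{DZ} approximate the K-energy by solving Monge--Amp\`ere equations, without using sections. Li, Sheng and Yao \cite{LSY} use $\Gamma$-convergence to study Chow weights of toric degenerations. The existence of cscK metrics has recently been characterized by strengthened forms of K-stability \cite{BJ,DZ,Tr}; see \cite{Liu} for a counterexample to the original conjecture. Theorem~\ref{converse} does not use these results.

\subsection{Outline}

In \S\ref{s_back} we state the known results that we need. In \S\ref{s_lower} we recover the K-energy from twisted cscK metrics, and prove two inequalities that are uniform over all potentials and all inner products. They are combined in \S\ref{s_proof} to prove Theorem~\ref{main}. Theorems~\ref{gamma} and \ref{converse} are completed in \S\ref{s_bal}.

\section{Background}\label{s_back}

\subsection{Potentials of finite energy}

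For $\psi\in\cH$, write $\tr_\psi$ for the trace with respect to $\omega_\psi$. Let $S_\psi=\tr_\psi\Ric(\omega_\psi^n)$ be the scalar curvature, and let $\bar S$ be its average. The differentials of our functionals at $\psi$ are the measures
\begin{equation}\label{differentials}
\rd E=\MA(\psi),\qquad \rd J_\chi=(\tr_\psi\chi-\bar\chi)\MA(\psi),\qquad \rd M=(\bar S-S_\psi)\MA(\psi).
\end{equation}
The functionals $I$, $J_\chi$ and $M$ are unchanged by adding constants to the potentials, and $J_\chi$ is linear in $\chi$. For $u,v\in\cE^1$, put
\[
Q(u,v)=E(u)-E(v)+\int_X(v-u)\MA(u).
\]
If $w\in\cH$, then
\begin{equation}\label{JQ}
J_{\omega_w}(v)-J_{\omega_w}(w)=Q(v,w),\qquad\text{and in particular}\qquad J_\omega(v)=E(v)-\int_Xv\MA(v).
\end{equation}
Indeed, the two sides have the same differential on $\cH$, and both vanish at $v=w$.

The following facts can be found in \cite{GZ,BBEGZ,BDL,DH}.

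\begin{prop}\label{facts}
Let $u,v,w,u_j\in\cE^1$.
\begin{enumerate}
\item[(a)] $0\leq(n+1)^{-1}I(u,v)\leq Q(u,v)\leq I(u,v)$, and $I(u,w)\leq C_n\big(I(u,v)+I(v,w)\big)$.
\item[(b)] $\sup u\leq\int u\MA(0)+C$, and hence $\sup u-E(u)\leq C+I(u)$. Also, $e^{-pu}$ is integrable for every $p>0$.
\item[(c)] $u$ is the limit of a decreasing sequence in $\cH$. Along any such sequence, $E(u_j)\to E(u)$ and $I(u_j,u)\to0$.
\item[(d)] $|J_\chi(u)|\leq C_\chi(1+I(u))$, and hence $M(u)\geq-C(1+I(u))$. If $I(u_j,u)\to0$, then $J_\chi(u_j)\to J_\chi(u)$ and $\liminf M(u_j)\geq M(u)$.
\item[(e)] If $I(u_j)$ and $M(u_j)$ are bounded above, then $I(u_j,u_\infty)\to0$ along a subsequence, for some $u_\infty\in\cE^1$. Moreover $\inf_{\cE^1}M=\inf_\cH M$.
\end{enumerate}
\end{prop}

\subsection{Envelopes}\label{s_env}

If $\phi$ is continuous and finite, then $P(\phi)$ is bounded and $\MA(P(\phi))$ is carried by the contact set $D=\{P(\phi)=\phi\}$ \cite{BB}. If $\phi$ is smooth, then $\omega_\phi\geq0$ on $D$, and
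\begin{equation}\label{berman}
\MA(P(\phi))=1_D\,\omega_\phi^n/V
\end{equation}
by \cite{Ber}.

These statements extend to weights that take the value $+\infty$; for \eqref{berman} we then assume that $\phi$ is smooth where it is finite. To see this, note that the $\omega$-psh functions below $\phi$ are uniformly bounded above on some ball, and therefore on $X$. Call the bound $C-1$. Choose a smooth nondecreasing function $\kappa$ with $\kappa(x)=x$ for $x\leq C$, with $\kappa(x)\leq x$ everywhere, and constant for large $x$. Then $\phi$ and $\kappa\circ\phi$ have the same envelope and the same contact set.

Thus for every weight $\phi$, the envelope $u=P(\phi)$ lies in $\cE^1$ and satisfies
\begin{equation}\label{contact}
u\leq\phi\ \text{ everywhere},\qquad u=\phi\ \text{ almost everywhere for }\MA(u).
\end{equation}

\subsection{Convexity}\label{s_convex}

A smooth path of potentials $w_\tau$ is a \emph{subgeodesic} if $\omega+dd^cw\geq0$ on the product of $X$ with a strip, where $\tau$ is the real part of the complex coordinate on the strip. The functional $E$ is convex along subgeodesics, and so is $E_\chi$ when $\chi\geq0$. The reason is that their second derivatives are fibre integrals of positive forms.

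By Chen's theorem \cite{Ch}, any two points of $\cH$ are joined by a \emph{geodesic} $w_\tau$, $0\leq\tau\leq1$. It is $C^1$ on $X\times[0,1]$, convex in $\tau$, and a uniform limit of smooth subgeodesics. The energy $E$ is affine along it.

We use Berndtsson's theorem \cite{Bn1} in the following form. Let $F$ be a line bundle on $X$. Give its pull-back to the product with a strip a smooth metric of semipositive curvature, independent of the imaginary part of the coordinate. Then minus the logarithm of the determinant of the induced $L^2$ inner product on $H^0(X,K_X\otimes F)$ is convex in $\tau$.

\subsection{Twisted cscK metrics}

\begin{dfn}
A \emph{twisted pair} $(\chi,\psi)$ consists of a K\"ahler form $\chi$ and a potential $\psi\in\cH$ such that
\begin{equation}\label{twisted}
S_\psi-\bar S=\tr_\psi\chi-\bar\chi .
\end{equation}
\end{dfn}

By \eqref{differentials}, this means that $\psi$ is a critical point of $M+J_\chi$.

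\begin{thm}[Chen--Cheng \cite{CC}]\label{CC}
Let $\chi$ be a K\"ahler form such that $M+J_\chi\geq\delta I-C$ on $\cH$, for some $\delta>0$. Then there is a twisted pair $(\chi,\psi)$. Furthermore, any minimizer of $M$ on $\cE^1$ is the smooth potential of a cscK metric.
\end{thm}

\subsection{The smooth case}

For a weight $\phi$ and an admissible measure $\nu$, define
\[
F_k(\phi,\nu)=k\big(E_k(\Hilb_k(\phi,\nu))-E(P(\phi))\big).
\]
For $u\in\cE^1$, put $W_\nu(u)=\Ent_\nu(u)-\frac12M(u)$ if $\Ent_\nu(u)<\infty$, and $W_\nu(u)=+\infty$ otherwise. Note that $\Ent_\nu(u)<\infty$ implies $M(u)<\infty$, since the density of $\nu$ is bounded. Theorem~\ref{main}(i) is the assertion that $F_k(\phi,\nu)\to W_\nu(P(\phi))$. If $\nu$ is a smooth volume form, \eqref{M} gives
\begin{equation}\label{W}
W_\nu=\tfrac12M+J_{\Ric\nu}+\Ent_\nu(0)\quad\text{on }\cE^1.
\end{equation}

Differentiating the determinant shows that, for smooth families of smooth functions $f_\tau$ and $g_\tau$,
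\begin{equation}\label{variation}
\frac{\rd}{\rd\tau}\,kE_k\big(\Hilb_k(\phi+f_\tau,e^{g_\tau}\nu)\big)=\int_X(k\dot f_\tau-\dot g_\tau)\,\beta_k(\phi+f_\tau,e^{g_\tau}\nu).
\end{equation}
For $\psi\in\cH$ and a smooth volume form $\nu$, the expansion of Tian, Catlin, Zelditch and Lu (see \cite[\S4.1]{MM}) reads
\begin{equation}\label{TYZ}
\beta_k(\psi,\nu)=\Big(1+\frac1k\Big(\tr_\psi\Ric\nu-\frac{S_\psi+\bar S}2\Big)+O(k^{-2})\Big)\MA(\psi).
\end{equation}
It holds in every $C^r$ norm, uniformly in compact smooth families of the data.

\begin{lem}\label{smooth}
For $\psi\in\cH$ and a smooth volume form $\nu$, we have $F_k(\psi,\nu)=W_\nu(\psi)+O(k^{-1})$. If $H=\Hilb_k(\psi,\MA(\psi))$, then $\FS_k(H)=\psi+O(k^{-2})$ in $C^2$, and $Z_k(H)=\frac12M(\psi)+O(k^{-1})$.
\end{lem}

\begin{proof}
Write $\nu=e^g\MA(0)$. Applying \eqref{variation} and \eqref{TYZ} to the path $e^{\tau g}\MA(0)$ gives $F_k(0,\nu)=\Ent_\nu(0)+O(k^{-1})$. Along the path $\tau\psi$, the same formulae show that the derivative of $F_k(\cdot,\nu)$ is that of $\frac12M+J_{\Ric\nu}$, up to $O(k^{-1})$. This proves the first statement.

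Now take $\nu=\MA(\psi)$. The estimate for $\FS_k(H)$ follows from \eqref{beta} and \eqref{TYZ}. Hence $Z_k(H)=-F_k(\psi,\MA(\psi))+O(k^{-1})=\frac12M(\psi)+O(k^{-1})$.
\end{proof}

\section{Lower bounds from twisted cscK metrics}\label{s_lower}

\subsection{Recovering the K-energy}

The first step shows that twisted pairs detect the value of $M$ at every point of $\cE^1$.

\begin{lem}\label{dual}
Let $u\in\cE^1$, let $A<M(u)$ be a real number, and let $\chi_0$ be a smooth closed real $(1,1)$-form. There is a twisted pair $(\chi,\psi)$ with $\chi\geq\chi_0$ and
\[
M(\psi)+J_\chi(\psi)-J_\chi(u)>A .
\]
\end{lem}

\begin{proof}
After enlarging $\chi_0$, we may assume that it is K\"ahler. For each positive integer $\lambda$, choose $w_\lambda\in\cH$ with $I(u,w_\lambda)\leq\lambda^{-2}$, and put $\chi_\lambda=\chi_0+\lambda\omega_{w_\lambda}$. By \eqref{JQ} and Proposition~\ref{facts}(a), for all $v\in\cE^1$,
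\begin{align}
M(v)+J_{\chi_\lambda}(v)-J_{\chi_\lambda}(u)
&=M(v)+J_{\chi_0}(v)-J_{\chi_0}(u)+\lambda\big(Q(v,w_\lambda)-Q(u,w_\lambda)\big)\nonumber\\
&\geq M(v)+J_{\chi_0}(v)-J_{\chi_0}(u)+c\lambda I(v,u)-2\lambda^{-1},\label{pen}
\end{align}
where $c>0$ depends only on $n$. By parts (a) and (d) of that proposition, the first three terms in \eqref{pen} have sum at least $-C(1+I(v,u))$, with $C$ independent of $v$ and $\lambda$. So for large $\lambda$, Theorem~\ref{CC} provides a twisted pair $(\chi_\lambda,\psi_\lambda)$.

Suppose that the left side, evaluated at $v=\psi_\lambda$, were at most $A$ for all large $\lambda$. Then $(c\lambda-C)I(\psi_\lambda,u)$ would be bounded above, so $I(\psi_\lambda,u)\to0$. Dropping the term $c\lambda I(\psi_\lambda,u)$ from \eqref{pen} and using Proposition~\ref{facts}(d), we would obtain $A\geq M(u)$. This is a contradiction.
\end{proof}

\subsection{The Chow norm}

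\begin{prop}\label{Zbound}
Let $(\chi,\psi)$ be a twisted pair. There are a constant $C$ and numbers $a_k\geq1$, with $a_k\to1$, such that the following holds for all large $k$. For every inner product $H$ on $R_k$, with $v=\FS_k(H)$,
\begin{equation}\label{Zineq}
a_kZ_k(H)+\tfrac12J_\chi(v)\geq\tfrac12\big(M(\psi)+J_\chi(\psi)\big)-\frac Ck\big(1+I(v)\big).
\end{equation}
\end{prop}

\begin{proof}
Consider the functional
\begin{align*}
\Psi_k(H)&=kE(\FS_k(H))+\tfrac12E_\chi(\FS_k(H))-\big(k+\tfrac12\bar\chi\big)E_k(H)\\
&=\Big(1+\frac{\bar\chi}{2k}\Big)Z_k(H)+\tfrac12J_\chi(\FS_k(H)),
\end{align*}
and let $H_0=\Hilb_k(\psi,\MA(\psi))$. By Lemma~\ref{smooth},
\begin{equation}\label{Psi0}
\Psi_k(H_0)=\tfrac12\big(M(\psi)+J_\chi(\psi)\big)+O(k^{-1}).
\end{equation}

Choose an $H_0$-orthonormal basis $(s_i)$ and real numbers $\lambda_i$ such that $(e^{k\lambda_i/2}s_i)$ is $H$-orthonormal. Both sides of \eqref{Zineq} are invariant under scaling of $H$, so we may assume that $\max\lambda_i=0$. Let $H_\tau$ be the inner product for which $(e^{k\tau\lambda_i/2}s_i)$ is orthonormal, and put $v_\tau=\FS_k(H_\tau)$. Then $v_\tau$ is a subgeodesic, and
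\[
E_k(H_\tau)=E_k(H_0)+\tau\bar\lambda,\qquad\bar\lambda=\frac1{N_k}\sum_i\lambda_i\leq0 .
\]
Thus $\Psi_k(H_\tau)$ is convex in $\tau$. Its derivative at $\tau=0$ is
\begin{equation}\label{der}
\int_X\dot v_0\,\big(k+\tfrac12\tr_{v_0}\chi\big)\MA(v_0)-\big(k+\tfrac12\bar\chi\big)\bar\lambda .
\end{equation}

Here
\[
\dot v_0=\frac1{N_kb_k}\sum_i\lambda_i|s_i|^2_{h^k}e^{-k\psi},\qquad
b_k=\frac{\beta_k(\psi,\MA(\psi))}{\MA(\psi)}=1+\frac{S_\psi-\bar S}{2k}+O(k^{-2}).
\]
Since $v_0=\psi+O(k^{-2})$ in $C^2$, equation \eqref{twisted} gives
\[
b_k^{-1}\big(k+\tfrac12\tr_{v_0}\chi\big)\MA(v_0)=\big(k+\tfrac12\bar\chi+r_k\big)\MA(\psi),\qquad|r_k|\leq C_1/k,
\]
where $C_1$ does not depend on $H$. The $s_i$ have unit length for $H_0$, so \eqref{der} is at least $-C_1|\bar\lambda|/k$. By convexity,
\begin{equation}\label{Psi1}
\Psi_k(H)\geq\Psi_k(H_0)-C_1|\bar\lambda|/k .
\end{equation}

It remains to bound $|\bar\lambda|$. Take an index $i$ with $\lambda_i=0$. As $\sup|s_i|^2_{h^k}e^{-k\psi}\geq1$, we have $\sup v\geq\inf\psi-k^{-1}\log N_k\geq-C$. Proposition~\ref{facts}(b) then gives $-E(v)\leq C+I(v)$. Also $E_k(H_0)$ is bounded, by Lemma~\ref{smooth}. Therefore
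\[
|\bar\lambda|=E_k(H_0)-E(v)+\frac{Z_k(H)}k\leq C+I(v)+\frac{Z_k(H)}k .
\]
Substituting this and \eqref{Psi0} in \eqref{Psi1} proves \eqref{Zineq}, with $a_k=1+\bar\chi/(2k)+C_1/k^2$.
\end{proof}

\begin{cor}\label{Zcor}
There is a constant $C$ such that, for all large $k$ and all $H$,
\begin{equation}\label{Zlinear}
Z_k(H)\geq-C\big(1+I(\FS_k(H))\big).
\end{equation}
If $u\in\cE^1$ and $I(\FS_k(H_k),u)\to0$, then $\liminf Z_k(H_k)\geq\frac12M(u)$.
\end{cor}

\begin{proof}
For the first statement, apply \eqref{Zineq} to any one twisted pair, and use Proposition~\ref{facts}(d). Such a pair exists by Lemma~\ref{dual}.

For the second, let $A<M(u)$ and take the pair given by Lemma~\ref{dual}. The numbers $I(\FS_k(H_k))$ are bounded and $J_\chi(\FS_k(H_k))\to J_\chi(u)$. So \eqref{Zineq} gives $\liminf Z_k(H_k)\geq A/2$.
\end{proof}

\subsection{The Gram determinant}\label{s_gram}

Let $\nu$ be a smooth volume form. Fix $m>0$ such that
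\[
\theta=\Ric\nu+m\omega\geq0 .
\]
For $k>m$ and $w\in\cE^1$, define
\[
G_k(w)=kE_k\big(\Hilb_k((1-m/k)w,\nu)\big)-(k-m)E(w).
\]
This is unchanged by adding a constant to $w$. The factor $1-m/k$ provides the positivity needed for Berndtsson's theorem. It will be removed in \S\ref{s_liminf}.

\begin{prop}\label{Gbound}
Let $(\chi,\psi)$ be a twisted pair with $\chi\geq2\theta$. There is a constant $C$ such that, for all large $k$ and all $w\in\cE^1$,
\begin{equation}\label{Gineq}
G_k(w)-J_\theta(w)+\tfrac12J_\chi(w)\geq\tfrac12\big(M(\psi)+J_\chi(\psi)\big)+\Ent_\nu(0)-\frac Ck\big(1+I(w)\big).
\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{facts} and monotone convergence, it is enough to treat $w\in\cH$. We may also assume that $\sup(w-\psi)=0$. The left side of \eqref{Gineq} is $\Phi_k(w)$, where
\[
\Phi_k=G_k+J_{\chi'},\qquad\chi'=\tfrac12\chi-\theta\geq0 .
\]

Let $w_\tau$ be the geodesic from $\psi$ to $w$. We claim that $\Phi_k(w_\tau)$ is convex. View $R_k$ as $H^0(X,K_X\otimes F)$, with $F=L^k\otimes K_X^{-1}$. For a smooth subgeodesic $\tilde w$, the metric on $F$ defined by $h^ke^{-(k-m)\tilde w}$ and $\nu$ has curvature
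\[
(k-m)(\omega+dd^c\tilde w)+\theta\geq0 .
\]
By \S\ref{s_convex}, both the first term of $G_k$ and the functional $E_{\chi'}$ are convex along $\tilde w$. This passes to the uniform limit $w_\tau$. Since $E(w_\tau)$ is affine, the claim follows.

Next we compute the value and the differential of $\Phi_k$ at $\psi$. Put $\nu'=e^{m\psi}\nu$, so that
\[
\Hilb_k((1-m/k)\psi,\nu)=\Hilb_k(\psi,\nu'),\qquad\Ric\nu'=\theta-m\omega_\psi .
\]
By Lemma~\ref{smooth}, \eqref{JQ} and \eqref{W},
\begin{align*}
G_k(\psi)=F_k(\psi,\nu')+mE(\psi)&=W_\nu(\psi)+mJ_\omega(\psi)+O(k^{-1})\\
&=\tfrac12M(\psi)+J_\theta(\psi)+\Ent_\nu(0)+O(k^{-1}).
\end{align*}
Hence
\begin{equation}\label{Phi0}
\Phi_k(\psi)=\tfrac12\big(M(\psi)+J_\chi(\psi)\big)+\Ent_\nu(0)+O(k^{-1}).
\end{equation}
Note that $\bar\theta=\bar S+mn$. By \eqref{variation} and \eqref{TYZ}, the differential of $\Phi_k$ at $\psi$ is the measure
\begin{multline*}
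(k-m)\big(\beta_k(\psi,\nu')-\MA(\psi)\big)+(\tr_\psi\chi'-\bar\chi')\MA(\psi)\\
=\Big(\tfrac12\big(\bar S-S_\psi+\tr_\psi\chi-\bar\chi\big)+O(k^{-1})\Big)\MA(\psi).
\end{multline*}
By \eqref{twisted}, this is $O(k^{-1})\MA(\psi)$.

The right derivative of $\Phi_k(w_\tau)$ at $\tau=0$ is the integral of $\dot w_0$ against this measure. For the determinant, this holds because $(w_\tau-\psi)/\tau\to\dot w_0$ uniformly. For $E_{\chi'}$, use in addition the formula
\[
E_{\chi'}(w_\tau)-E_{\chi'}(\psi)=\frac1V\sum_{j=0}^{n-1}\int_X(w_\tau-\psi)\,\chi'\wedge\omega_{w_\tau}^j\wedge\omega_\psi^{n-1-j}
\]
and the weak convergence of the measures in it as $\tau\to0$. The argument for $E$ is the same.

Finally, $\dot w_0\leq w-\psi\leq0$ by convexity in $\tau$. Since $E(w_\tau)$ is affine and $\sup w\geq\inf\psi$, we get
\[
\int_X|\dot w_0|\MA(\psi)=E(\psi)-E(w)\leq C+I(w).
\]
Thus $\Phi_k(w)\geq\Phi_k(\psi)-Ck^{-1}(1+I(w))$. Together with \eqref{Phi0}, this proves \eqref{Gineq}.
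\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s_proof}

\subsection{The lower bound for $F_k$}\label{s_liminf}

To pass from $G_k$ to $F_k$ we need the following estimate.

\begin{lem}\label{dilate}
Let $u\in\cE^1$ satisfy $\sup u=-1$, and let $b>1$. There is $w\in\cE^1$ with $w\leq bu$ and
\begin{equation}\label{dil}
E(w)\geq E(u)+(b-1)b^n\int_Xu\MA(u).
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $u$ is any nonpositive element of $\cH$, and let $w=P(bu)$. On the contact set,
\[
0\leq\omega+b\,dd^cu=b\,\omega_u-(b-1)\omega\leq b\,\omega_u .
\]
So \eqref{berman} gives $\MA(w)\leq b^n\MA(u)$. Since $Q(w,u)\geq0$, and $w=bu$ almost everywhere for $\MA(w)$,
\[
E(w)-E(u)\geq\int_X(w-u)\MA(w)=(b-1)\int_Xu\MA(w)\geq(b-1)b^n\int_Xu\MA(u).
\]

In general, take $u_j\in\cH$ decreasing to $u$. Then $u_j\leq0$ for large $j$, and the functions $w_j=P(bu_j)$ decrease. The right side of \eqref{dil} converges along $u_j$, by \eqref{JQ} and Proposition~\ref{facts}. Thus $E(w_j)$ is bounded below, so $w=\lim w_j$ belongs to $\cE^1$ and has the required properties.
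\end{proof}

\begin{prop}\label{Fliminf}
Let $\phi_k$ be weights, and let $\nu$ be admissible for all of them. Suppose that $I(P(\phi_k),u)\to0$ for some $u\in\cE^1$. Then
\[
\liminf_{k\to\infty}F_k(\phi_k,\nu)\geq W_\nu(u).
\]
\end{prop}

\begin{proof}
Assume first that $\nu$ is a smooth volume form, and use the notation of \S\ref{s_gram}. Adding constants to the $\phi_k$, we may suppose that $u_k=P(\phi_k)$ has supremum $-1$. The integrals $\int u_k\MA(u_k)=\int u_k\MA(0)-I(u_k)$ are then bounded.

Apply Lemma~\ref{dilate} to $u_k$ with $b=k/(k-m)$, and call the result $w_k$. Since $w_k\leq bu_k\leq u_k$,
\[
Q(u_k,w_k)\leq E(u_k)-E(w_k)=O(k^{-1}).
\]
Hence $I(w_k,u)\to0$. Moreover $(1-m/k)w_k\leq u_k\leq\phi_k$, so
\[
\Hilb_k(\phi_k,\nu)\leq\Hilb_k((1-m/k)w_k,\nu).
\]
Using $(k-m)(b-1)=m$, together with \eqref{dil} and \eqref{JQ}, we obtain
\begin{align*}
F_k(\phi_k,\nu)&\geq G_k(w_k)+(k-m)\big(E(w_k)-E(u_k)\big)-mE(u_k)\\
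&\geq G_k(w_k)+mb^n\int_Xu_k\MA(u_k)-mE(u_k)\\
&=G_k(w_k)-mJ_\omega(u_k)+O(k^{-1}).
\end{align*}
Let $A<M(u)$, and take the twisted pair given by Lemma~\ref{dual} with $\chi_0=2\theta$. By Proposition~\ref{Gbound} and Proposition~\ref{facts}(d),
\[
\liminf F_k(\phi_k,\nu)\geq\tfrac12A+J_\theta(u)-mJ_\omega(u)+\Ent_\nu(0)=\tfrac12A+J_{\Ric\nu}(u)+\Ent_\nu(0).
\]
Letting $A\to M(u)$ and using \eqref{W} finishes the proof for smooth $\nu$.

For general $\nu=e^g\MA(0)$, choose smooth functions $g_j$ decreasing to $g$, and put $\nu_j=e^{g_j}\MA(0)$. Then $F_k(\phi_k,\nu)\geq F_k(\phi_k,\nu_j)$, so $\liminf F_k(\phi_k,\nu)\geq W_{\nu_j}(u)$ for every $j$. If $M(u)=\infty$, the right side is already infinite. Otherwise $\Ent_{\nu_j}(u)$ increases to $\Ent_\nu(u)$ by monotone convergence, and so $W_{\nu_j}(u)\to W_\nu(u)$.
\end{proof}

Taking $\phi_k=\phi$ proves Theorem~\ref{main}(i) when the entropy is infinite.

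\subsection{An entropy identity}\label{s_identity}

From now on suppose that $\Ent_\nu(u)<\infty$, where $u=P(\phi)$. Put
\[
H_k=\Hilb_k(\phi,\nu),\qquad v_k=\FS_k(H_k),\qquad\beta_k=\beta_k(\phi,\nu),
\]
and let
\[
K_k=\int_X\log\frac{\MA(u)}{\beta_k}\,\MA(u)
\]
be the relative entropy of the two probability measures $\MA(u)$ and $\beta_k$. By Pinsker's inequality,
\begin{equation}\label{pinsker}
2K_k\geq\|\beta_k-\MA(u)\|^2_{\mathrm{TV}} .
\end{equation}

\begin{lem}\label{identity}
For all large $k$,
\begin{equation}\label{id}
F_k(\phi,\nu)+Z_k(H_k)+K_k+kQ(u,v_k)=\Ent_\nu(u).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{beta} and \eqref{contact}, $\log(\beta_k/\nu)=k(v_k-u)$ almost everywhere for $\MA(u)$. This function is integrable for $\MA(u)$, because $u\in\cE^1$ and $v_k$ is smooth. Hence
\[
K_k=\Ent_\nu(u)-k\int_X(v_k-u)\MA(u).
\]
On the other hand, the definitions of $F_k$, $Z_k$ and $Q$ give
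\[
F_k(\phi,\nu)+Z_k(H_k)=k\big(E(v_k)-E(u)\big)=k\int_X(v_k-u)\MA(u)-kQ(u,v_k).
\]
Adding these two equations gives \eqref{id}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{main}}

We first show that $v_k$ approaches $u$. By Proposition~\ref{Fliminf}, $F_k(\phi,\nu)$ is bounded below. By \eqref{Zlinear} and Proposition~\ref{facts}(a),
\[
Z_k(H_k)\geq-C\big(1+Q(u,v_k)\big).
\]
Since $K_k\geq0$, the identity \eqref{id} shows that $(k-C)Q(u,v_k)$ is bounded above. Therefore $I(v_k,u)\to0$, and the second part of Corollary~\ref{Zcor} applies.

We now have lower bounds for all four terms on the left of \eqref{id}:
\[
\liminf F_k(\phi,\nu)\geq\Ent_\nu(u)-\tfrac12M(u),\quad
\liminf Z_k(H_k)\geq\tfrac12M(u),\quad K_k\geq0,\quad kQ(u,v_k)\geq0 .
\]
These bounds are finite and add up to the right side of \eqref{id}. Each term must therefore converge to its bound:
\begin{equation}\label{limits}
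F_k(\phi,\nu)\to W_\nu(u),\qquad Z_k(H_k)\to\tfrac12M(u),\qquad K_k\to0,\qquad kQ(u,v_k)\to0 .
\end{equation}
The first limit is part (i). The last two give part (ii), by \eqref{pinsker} and Proposition~\ref{facts}(a).

For part (iii), let $\phi$ be continuous and put $u_\tau=P(\phi+\tau f)$. Then $|u_\tau-u|\leq|\tau|\sup|f|$, and integration by parts gives
\[
\Big|\int_Xf\big(\MA(u_\tau)-\MA(u)\big)\Big|
=\frac1V\Big|\sum_{j=0}^{n-1}\int_X(u_\tau-u)\,dd^cf\wedge\omega_{u_\tau}^j\wedge\omega_u^{n-1-j}\Big|\leq C|\tau| .
\]
By \eqref{contact}, $u_\tau=\phi+\tau f\geq u+\tau f$ almost everywhere for $\MA(u_\tau)$. As $Q(u_\tau,u)\geq0$, it follows that
\begin{equation}\label{Etau}
E(u_\tau)-E(u)\geq\int_X(u_\tau-u)\MA(u_\tau)\geq\tau\int_Xf\MA(u)-C\tau^2 .
\end{equation}

The function $\tau\mapsto E_k(\Hilb_k(\phi+\tau f,\nu))$ is concave. This follows from H\"older's inequality and the formula
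\[
\det\Hilb_k(\phi+\tau f,\nu)=\frac1{N_k!}\int_{X^{N_k}}\big|\det(e_i(x_j))\big|^2_{h^k}\,e^{-k\sum_j(\phi+\tau f)(x_j)}\,\rd\nu^{\otimes N_k},
\]
where $(e_i)$ is the reference basis. By \eqref{variation}, its derivative at $\tau=0$ is $\int f\beta_k$. Hence
\[
\tau\int_Xf\beta_k\geq E(u_\tau)-E(u)+\frac1k\big(F_k(\phi+\tau f,\nu)-F_k(\phi,\nu)\big).
\]
Fix $\delta>0$ and take $\tau=\pm\delta k^{-1/2}$. Then $I(u_\tau,u)\to0$ as $k\to\infty$. By Proposition~\ref{Fliminf} and \eqref{limits}, the difference of the two values of $F_k$ has nonnegative lower limit. Using \eqref{Etau} with both signs of $\tau$, we find that
\[
\limsup_{k\to\infty}k^{1/2}\Big|\int_Xf\big(\beta_k-\MA(u)\big)\Big|\leq C\delta .
\]
Since $\delta$ is arbitrary, this proves (iii). \qed

\section{Balanced metrics and the K-energy}\label{s_bal}

\begin{proof}[Proof of Theorem~\ref{gamma}]
The inequality is contained in Corollary~\ref{Zcor}. The second assertion follows from \eqref{limits}, with $\phi=u$ and $\nu=\MA(0)$.
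\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Put $\mu=\inf_\cH M$. If $\psi$ is the potential of a cscK metric, then $M(\psi)=\mu$ by \cite{BBe}. Lemma~\ref{smooth} shows that $H_k=\Hilb_k(\psi,\MA(\psi))$ satisfies (ii).

Conversely, assume (ii), and let $\Lambda$ be an upper bound for $I(\FS_k(H_k))$. By \eqref{Zlinear}, $Z_k(H_k)$ is bounded below. It follows that $\mu>-\infty$ and that $Z_k(H_k)$ is bounded. For each $\lambda>0$, \eqref{JQ} and Proposition~\ref{facts}(a) give
\[
M+J_{\lambda\omega}\geq\mu+\frac{\lambda}{n+1}\,I .
\]
So Theorem~\ref{CC} provides a twisted pair $(\lambda\omega,\psi_\lambda)$. Apply \eqref{Zineq} to this pair and to $H_k$, and let $k\to\infty$ with $\lambda$ fixed. Since $J_\omega\leq I$, we obtain
\[
M(\psi_\lambda)+\lambda J_\omega(\psi_\lambda)\leq\mu+\lambda\Lambda .
\]
But $M(\psi_\lambda)\geq\mu$ and $J_\omega\geq I/(n+1)$. Therefore
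\[
I(\psi_\lambda)\leq(n+1)\Lambda,\qquad M(\psi_\lambda)\leq\mu+\lambda\Lambda .
\]
Now let $\lambda\to0$. By Proposition~\ref{facts}(d) and (e), a subsequence of the $\psi_\lambda$ converges to a minimizer of $M$ on $\cE^1$. By Theorem~\ref{CC}, this minimizer is the potential of a cscK metric.

Finally, suppose that the $H_k$ are balanced, so that they minimize $Z_k$. For every $\psi\in\cH$, Lemma~\ref{smooth} gives
\[
\limsup2Z_k(H_k)\leq\lim2Z_k\big(\Hilb_k(\psi,\MA(\psi))\big)=M(\psi).
\]
Thus (ii) holds as soon as $I(\FS_k(H_k))$ is bounded.
\end{proof}

\end{document}
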